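\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Floc}{F^{\mathrm{loc}}}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\title{Quadratic Probing Without Smoothing:\\ Tight Bounds for Insertions and Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotic cost of quadratic probing with its usual offsets $0,1,4,9,\ldots$ at load factor $1-\eps$. Under anti-Robin Hood ordering, every query takes expected time $O(\log\eps^{-1})$. This is optimal for that ordering, and was previously known only for randomly chosen offsets. Under the default ordering, in which keys never move, an insertion takes expected time $\Theta(\eps^{-1})$. This is the bound conjectured since the early 1970s; the best previous bound was $\eps^{-1-o(1)}$, for prime table sizes $n$ and $\eps>1/\sqrt{\log n}$.

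Both results hold for every table size $n$ and all $\eps\ge n^{-1/2+\gamma}$, where $\gamma>0$ is any constant. They also hold for the triangular offsets $0,1,3,6,\ldots$. For prime $n$ and all smaller $\eps$, we determine the insertion time up to a factor polylogarithmic in $\eps^{-1}$.
\end{abstract}

\section{Introduction}

The earliest open-addressed hash tables, built in the 1950s, resolved collisions by scanning consecutive slots. Knuth \cite{Knuth} showed that this rule, \defn{linear probing}, needs $\Theta(\eps^{-2})$ expected probes to insert a key when an $\eps$ fraction of the slots is free. Independent random probes would need only $\eps^{-1}$. In 1968, Maurer \cite{Maurer} suggested closing the gap with \defn{quadratic probing}, which stores a key $x$ in the first free slot among
\[
  h(x),\ h(x)+1,\ h(x)+4,\ h(x)+9,\ \ldots \pmod n .
\]
It was soon conjectured \cite{HD} that this achieves expected insertion time $O(\eps^{-1})$.

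Rigorous bounds at high load appeared only in 2026. Hu, Kuszmaul, Liang, Walzer, Yu, and Zhou \cite{HKLa} studied the \defn{anti-Robin Hood ordering}, which awards a contested slot to the key that is closer to its home. Their main theorem says that almost every \emph{random} offset sequence of quadratic growth gives expected query time $O(\log\eps^{-1})$ under this ordering. They left the case of the squares open. In a second paper \cite{HKLb}, the same authors analyzed the squares under the default ordering, and bounded the expected insertion time by $\eps^{-1-o(1)}$ for prime $n$ and $\eps>1/\sqrt{\log n}$. Two questions remain:
\begin{enumerate}
\item Do the squares themselves give logarithmic query time under anti-Robin Hood ordering?
\item Is the conjectured insertion time of $O(\eps^{-1})$ correct?
\end{enumerate}

\subsection{Contribution}

We answer both questions positively, for every table size $n$ and all $\eps\ge n^{-1/2+\gamma}$. Table~\ref{tab:results} compares the results with earlier ones.

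\paragraph{Anti-Robin Hood without random offsets.}
Theorem~\ref{thm:arh} shows that, with the offsets $j^2$, successful and unsuccessful queries take expected time $O(\log\eps^{-1})$. The proof in \cite{HKLa} uses the randomness of each new offset to make waiting keys meet free slots. We take the randomness from the keys instead: the keys that cross a given point of the table are independent of the keys that hash beyond it.

\paragraph{The insertion-time conjecture.}
Theorem~\ref{thm:default} shows that ordinary quadratic probing has expected insertion time $\Theta(\eps^{-1})$. It follows that the average successful query takes expected time $\Theta(\log\eps^{-1})$.

\paragraph{Beyond the divisor bound.}
The $o(1)$ in \cite{HKLb} arises because some integers are differences of two squares in many ways. To remove it, one must show that the distances between free slots do not favor these integers. We deduce this from one property: the number of free slots in every fixed set has Gaussian tails. The resulting statement, Proposition~\ref{prop:core}, is about random sets in general, and both theorems rest on it.

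\paragraph{What remains open.}
Our tight bounds do not cover $\eps\le n^{-1/2+o(1)}$. In particular, our range is slightly smaller than the range $\eps\ge C n^{-1/2}\log n$ obtained for random offsets in \cite{HKLa}. For the default ordering and prime $n$, we prove the bound $O(\eps^{-1}\log^4\eps^{-1})$ down to the last free slot (Theorem~\ref{thm:prime}). Our hidden constants are large, and we have not tried to optimize them.

\begin{table}[t]
\centering
\caption{Expected times at load factor $1-\eps$. ARH stands for anti-Robin Hood.}
\label{tab:results}
\small
\begin{tabular}{lllll}
\toprule
offsets & operation & time & range & reference\\
\midrule
random, degree 2 & ARH query & $\Theta(\log\eps^{-1})$ & $\eps\ge Cn^{-1/2}\log n$ & \cite{HKLa}\\
squares & ARH query & $\Theta(\log\eps^{-1})$ & $\eps\ge n^{-1/2+\gamma}$ & Thm.~\ref{thm:arh}\\
\midrule
any permutation & default insertion & $O(\eps^{-2})$ & all $\eps$ & \cite{GPWb}\\
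squares & default insertion & $\eps^{-1-o(1)}$ & $n$ prime, $\eps>1/\sqrt{\log n}$ & \cite{HKLb}\\
squares & default insertion & $\Theta(\eps^{-1})$ & $\eps\ge n^{-1/2+\gamma}$ & Thm.~\ref{thm:default}\\
squares & default insertion & $O(\eps^{-1}\log^4\eps^{-1})$ & $n$ prime, all $\eps\le1/2$ & Thm.~\ref{thm:prime}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Other related work}

Kuszmaul and Xi \cite{KX} proved constant expected insertion time for quadratic probing at load factors up to about $0.089$. Guo, Pettie, and Wan \cite{GPWa} raised this to about $0.376$. For arbitrary fixed offsets, Zamir \cite{Zamir} proved the bound $O(\eps^{-2}\log n)$, and Guo, Pettie, and Wan \cite{GPWb} improved it to $O(\eps^{-2})$. The latter paper shows that any $k$ given slots are all occupied with probability at most $e^{-\eps^2k/2}$. Our Proposition~\ref{prop:regular} is a two-sided, Poissonized relative of that estimate.

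We borrow several ideas. The round-by-round view of anti-Robin Hood ordering, its locality, and the plan of proving a feedback inequality between scales come from \cite{HKLa}. The observation that the covariances between free slots are nonnegative and sum to at most one comes from \cite{HKLb}. Our concentration bound is a Herbst-type argument based on Wu's inequality \cite{Wu}. The moment computation in Lemma~\ref{lem:small} follows the fundamental lemma of Montgomery and Vaughan \cite{MV}. Lemma~\ref{lem:large} uses the fingerprint idea of Kleitman and Winston \cite{KW}.

\subsection{Outline}

Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:arh} develops the shared tools and applies them to anti-Robin Hood ordering. Section~\ref{sec:default} treats the default ordering, and Section~\ref{sec:lower} records the matching lower bounds. Routine proofs are in the appendices.

\section{Preliminaries}
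\label{sec:prelim}

The slots are indexed by $\Z_n$. Each key has an independent, uniformly random \defn{home}, and there are no deletions. The offsets are either $r_j=j^2$ or $r_j=j(j+1)/2$. A key with home $x$ probes $x+r_0,\ldots,x+r_{n-1}$. These probes need not cover the table, so, as in \cite{HKLb}, they are followed by a scan of $x,x+1,\ldots,x+n-1$. Time is measured in probes. Load factor $1-\eps$ means that there are exactly $m=(1-\eps)n$ keys.

Both offset sequences have the following properties.
\begin{itemize}
\item[(Q1)] For $j\ge1$, we have $j^2/2\le r_j\le j^2$ and $j\le r_j-r_{j-1}\le2j$.
\item[(Q2)] Each pair $i<j$ can be assigned a factorization $r_j-r_i=ab$ with $1\le a\le j$ and $1\le b\le2j$, so that no $(a,b)$ is assigned more than twice.
\end{itemize}
For (Q2), use $(j-i)(j+i)$ for the squares, and halve the even factor of $(j-i)(j+i+1)$ for the triangular numbers. The number of divisors of $d$ satisfies $\tau(d)=d^{o(1)}$. Hence a nonzero integer of absolute value at most $n^2$ is a difference of two offsets in at most $n^{o(1)}$ ways.

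We write $[L]=\{1,\ldots,L\}$, $e(\theta)=e^{2\pi i\theta}$, and
\[
  k_*=\lfloor\sqrt n/3\rfloor,\qquad \eta=1/2000 .
\]
The symbols $\lesssim$, $\gtrsim$, $\asymp$ hide absolute constants. In statements involving $\gamma$, the other asymptotic notation may depend on $\gamma$, and we assume that $n$ is large in terms of $\gamma$. This loses nothing, since no key has more than $2n$ probes.

\paragraph{The default ordering.}
Keys are inserted one at a time, and each stays in the first free slot that it probes. We write $F$ for the final set of free slots. The following fact is standard (compare \cite{HKLb,GPWb}).

\begin{lemma}\label{lem:mono}
Suppose that each key has an arbitrary finite list of slots to probe, and is discarded if all of them are occupied. Deleting keys, or replacing lists by prefixes, can only shrink the final occupied set. Adding one key anywhere in the insertion order adds at most one slot to that set.
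\end{lemma}

\paragraph{Poissonization.}
In the \defn{Poissonized table of intensity $t$}, the keys form a Poisson process on $\Z_n\times[0,1]$ with intensity measure $t\,dy$, where $dy$ is counting measure times Lebesgue measure. The first coordinate is the home. The second gives the insertion order or breaks ties. Keys that find the table full are discarded. Unless stated otherwise, $t=1-\eps$. We have $\Pr[\mathrm{Poisson}(m)\ge m]\ge1/2$ for integers $m$. So if adding keys cannot decrease a nonnegative quantity, its expectation with exactly $m$ keys is at most twice its Poissonized expectation.

For a bounded function $X$ of the keys, let $\nabla_yX$ be its change when the key $y$ is added. We use three known facts. The first is $\frac{d}{dt}\E_tX=\E_t\int\nabla_yX\,dy$. The second is Harris's inequality: two bounded functions that are both increasing, or both decreasing, have nonnegative covariance. See \cite{LP} for both. The third is Wu's inequality \cite{Wu}. With $\Ent(Y)=\E[Y\log Y]-\E Y\log\E Y$, it states that
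\begin{equation}\label{eq:wu}
  \Ent_t(e^X)\le t\,\E_t\Big[e^X\int\big(\nabla_yX\,e^{\nabla_yX}-e^{\nabla_yX}+1\big)\,dy\Big].
\end{equation}

\paragraph{The anti-Robin Hood ordering.}
Here a slot prefers the key that reaches it on an earlier probe, with ties broken by independent random priorities. An evicted key resumes its own probe sequence. A query stops when it finds its key or a slot that would accept that key. The final table does not depend on the insertion order, and it can be built in \defn{rounds} \cite[Sections 2 and 5.3]{HKLa}. Initially all keys wait at their homes. In round $j=0,1,\ldots$, every home $x$ with a waiting key places its highest-priority waiting key in slot $x+r_j$, provided that this slot is free.

After $k$ rounds, that is, after rounds $0,\ldots,k-1$, let $F_k$ be the set of free slots and $U_k$ the set of homes with a waiting key. In the Poissonized table, let $u_k$ be the expected number of keys then waiting at a given home, and let $f_k=\Pr[0\in F_k]$. Counting the placed keys gives
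\[
  f_k=\eps+u_k .
\]

\begin{lemma}\label{lem:rounds}
Let $1\le k\le n$.
\begin{itemize}
\item[(a)] Adding a key has exactly one of two effects after $k$ rounds: one home has one more waiting key, or one more slot is occupied.
\item[(b)] Whether $x\in U_k$ depends only on the keys with homes in $[x,x+r_{k-1}]$. Whether $z\in F_k$ depends only on the keys with homes in $[z-r_{k-1},z]$.
\item[(c)] At intensity at most $1$, we have $u_k/2\le\Pr[0\in U_k]\le u_k$.
\end{itemize}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:facts}.

\section{Upper Bounds for Anti-Robin Hood Ordering}
\label{sec:arh}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:arh}
Fix $\gamma>0$ and let $n^{-1/2+\gamma}\le\eps\le1/2$. In a quadratic probing table with $n$ slots, load factor $1-\eps$, and anti-Robin Hood ordering, a query for any fixed key, present or absent, takes expected time $O(\log\eps^{-1})$.
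\end{theorem}

The insertions together make as many probes as it takes to query each stored key once. So filling the table takes expected time $O(n\log\eps^{-1})$.

\subsection{Intuition of the Proof}

The first $k$ probes of a key contain $\eps k$ free slots on average. We want the actual number to be close to this as soon as $\eps k$ is a large constant. Its variance is a sum over pairs of free slots, and by (Q2) each pair is weighted by the number of ways to factor its distance. The danger is therefore that the free slots crowd into a few residue classes.

We first show that the free slots do not crowd into any \emph{fixed} set, with Gaussian error probability. This allows union bounds over large families of sets. We then show that any harmful arithmetic structure would be detected by a small enough family. For small moduli, the family comes from a net of periodic functions. For large moduli, it is indexed by a few of the free slots themselves.

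For anti-Robin Hood ordering, it is not enough that a typical home sees many free slots, because the homes with waiting keys are rare. We therefore cut the table at a point and follow a group of waiting keys across the cut. The group is independent of the vacancies left by the keys on the far side, so most of its members see many vacancies. A member keeps waiting only if keys from near the cut take all of these vacancies, and there are too few such keys for this to happen often.

\subsection{Concentration Bounds for Arbitrary Sets}

Let $\phi(\lambda)=(e^\lambda-1)/\lambda$, with $\phi(0)=1$. The next lemma bounds an exponential moment by a mean at a different intensity.

\begin{lemma}\label{lem:shift}
Let $X$ be a bounded function of the keys such that $\nabla_yX\in\{0,1\}$ always. For all $t>0$ and real $\lambda$,
\[
  \log\E_te^{\lambda X}\le\lambda\,\E_{t\phi(\lambda)}X .
\]
\end{lemma}

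\begin{proof}
Let $H(s,\mu)=\mu^{-1}\log\E_se^{\mu X}$, extended continuously by $H(s,0)=\E_sX$. Put $I=\E_s[e^{\mu X}\int\nabla_yX\,dy]/\E_se^{\mu X}$. For $\mu\neq0$, the derivative formula and \eqref{eq:wu} give
\[
  \partial_sH=\phi(\mu)I,\qquad
  \partial_\mu H=\frac{\Ent_s(e^{\mu X})}{\mu^2\,\E_se^{\mu X}}\le s\,\phi'(\mu)I .
\]
Hence $\mu\mapsto H\big(t\phi(\lambda)/\phi(\mu),\mu\big)$ is nonincreasing. Its value at $\lambda$ is $H(t,\lambda)$, and its value at $0$ is $\E_{t\phi(\lambda)}X$. Comparing the two and multiplying by $\lambda$ proves the claim for either sign of $\lambda$.
\end{proof}

\begin{definition}
Let $S\subseteq\Z_n$ be a random set whose distribution is invariant under rotations. Its \defn{density} is $\Pr[0\in S]$. Put
\[
  P(d)=\Pr[0\in S\text{ and }d\in S],\qquad \kappa(d)=P(d)-\Pr[0\in S]^2 .
\]
We call $S$ \defn{$\rho$-tame} if, for every fixed set $A$ and every $\lambda\ge0$,
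\[
  \log\E e^{\lambda|S\cap A|}\le(\rho\lambda+3\lambda^2)|A| .
\]
We call $S$ \defn{regular} if $\kappa\ge0$, $\sum_{d\in\Z_n}\kappa(d)\le1$, and $\log\E e^{\lambda(|S\cap A|-\E|S\cap A|)}\le\lambda^2|A|$ for every fixed $A$ and every real $\lambda$.
\end{definition}

A regular set of density at most $\rho$ is $\rho$-tame. A $\rho$-tame set has density at most $\rho$, and Markov's inequality gives
\begin{equation}\label{eq:tail}
  \Pr\big[\,|S\cap A|>\rho|A|+y\sqrt{|A|}\,\big]\le e^{-y^2/12}\qquad(y\ge0).
\end{equation}

\begin{proposition}\label{prop:regular}
In a Poissonized table of intensity $t\le1$, the sets $F$, $F_k$, and $U_k$ are regular.
\end{proposition}

\begin{proof}
A set is regular if and only if its complement is. So let $S$ be $U_k$ or the complement of $F$ or $F_k$. By Lemmas~\ref{lem:mono} and~\ref{lem:rounds}(a), adding a key removes nothing from $S$ and adds at most one element. Harris's inequality gives $\kappa\ge0$.

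Let $X=|S\cap A|$. By symmetry, $\E_sX=\frac{|A|}n\E_s|S|$, and so $0\le\frac d{ds}\E_sX\le|A|$ for every $s>0$. Lemma~\ref{lem:shift} now gives
\[
  \log\E_te^{\lambda(X-\E_tX)}\le\lambda\big(\E_{t\phi(\lambda)}X-\E_tX\big)\le t|A|(e^\lambda-1-\lambda).
\]
This is at most $\lambda^2|A|$ for $|\lambda|\le1$. For $|\lambda|>1$, the required bound follows from $|X-\E X|\le|A|$. Finally, letting $\lambda\to0$ with $A=\Z_n$ gives $n\sum_d\kappa(d)=\Var|S|\le n$.
\end{proof}

\subsection{Sampling a Tame Set Along the Probe Sequence}

The following estimate is the core of the paper.

\begin{proposition}\label{prop:core}
Let $S$ be $\rho$-tame and let $1\le k\le k_*$. Let $X=|S\cap A|$, where $A$ is a fixed subset of $x+\{r_0,\ldots,r_{k-1}\}$ or of $x-\{r_0,\ldots,r_{k-1}\}$ for some $x$. Then
\begin{itemize}
\item[(a)] $\E X^2\lesssim(1+\rho k)^2$;
\item[(b)] if $S$ is also regular, then $\Var X\lesssim(1+\rho k)^{2-\eta}$.
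\end{itemize}
\end{proposition}

We need three lemmas. In all of them, $S$ is $\rho$-tame, $2\le L\le n$, and
\[
  T=S\cap[L],\qquad N=\rho L+\sqrt L .
\]
For a random variable $Y$, we write $\|Y\|_{(p)}=(\E|Y|^p)^{1/p}$.

\begin{lemma}[Small families]\label{lem:family}
Let $H\ge1$, $0<\alpha\le1$, and $p\ge4$.
\begin{itemize}
\item[(a)] For a fixed family of at most $e^H$ sets $A\subseteq[L]$ with $|A|\le\alpha L$, we have $\|\max_A|T\cap A|\|_{(4)}\lesssim N\sqrt{\alpha H}$. In particular, $\||T|\|_{(4)}\lesssim N$.
\item[(b)] For a fixed family of at most $e^H$ functions $g$ with $\sum_{z\in[L]}|g(z)|^p\le L$, we have $\|\max_g\sum_{z\in T}|g(z)|\|_{(4)}\lesssim NH^{1/p}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:tail}, the maximum in (a) exceeds $\rho\alpha L+y\sqrt{\alpha L}$ with probability at most $e^{H-y^2/12}$. Integrating this tail proves (a).

For (b), write $\sum_{z\in T}|g(z)|\le v_0|T|+\int_{v_0}^\infty|T\cap\{|g|>v\}|\,dv$ with $v_0=H^{1/p}$. The set $\{|g|>v\}$ has size at most $v^{-p}L$. By (a) and Minkowski's inequality, the norm in question is
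\[
  \lesssim Nv_0+N\sqrt H\int_{v_0}^\infty v^{-p/2}\,dv\lesssim NH^{1/p}.\qedhere
\]
\end{proof}

Let $\sum_a^*$ denote a sum over the residues $a$ modulo $q$ that are coprime to $q$. We measure the bias of $T$ modulo $q$ by
\[
  \nu_q=\Big(\sum\nolimits_a^*\Big|\sum_{z\in T}e(az/q)\Big|^2\Big)^{1/2}.
\]

\begin{lemma}[Small moduli]\label{lem:small}
For every integer $1\le Q\le L^{1/64}$,
\[
  \E\sum_{Q\le q<2Q}\nu_q^2\lesssim Q^{7/8}(\rho L)^{1/2}N^{3/2}.
\]
\end{lemma}

\begin{proof}
Throughout, $q$ ranges over $[Q,2Q)$. We bound $\max_q\nu_q$ and $\sum_q\nu_q$ separately.

\emph{The maximum.} Let $Y$ be the largest number of elements of $T$ in one residue class, over all moduli $q$. By Parseval's identity,
\[
  \nu_q^2\le q\sum_{b\bmod q}|T\cap(b+q\Z)|^2\le2Q\,|T|\,Y .
\]
There are at most $2Q^2$ classes, each with at most $2L/Q$ elements of $[L]$. Lemma~\ref{lem:family}(a) gives $\|Y\|_{(4)}\lesssim N\sqrt{\log(2Q)/Q}$.

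\emph{The sum.} Consider the functions $G=\sum_qG_q$, where $G_q(z)=\sum_a^*\alpha_{a,q}e(az/q)$ and $\sum_a^*|\alpha_{a,q}|^2\le1$ for each $q$. Then $\sum_q\nu_q=\sup_G|\sum_{z\in T}G(z)|$. The coefficient vectors form the unit ball of a normed space of real dimension at most $4Q^2$. This ball has a $\frac12$-net of size at most $5^{4Q^2}$, and the supremum is at most twice the maximum over the net. We claim that every such $G$ satisfies
\begin{equation}\label{eq:moment}
  \frac1L\sum_{z\in[L]}|G(z)|^{32}\lesssim Q^{17}.
\end{equation}
Given this, Lemma~\ref{lem:family}(b) with $p=32$ and $H\asymp Q^2$ yields $\|\sum_q\nu_q\|_{(4)}\lesssim NQ^{19/32}$. H\"older's inequality then proves the lemma:
\[
  \E\sum_q\nu_q^2\le\sqrt{2Q}\,(\E|T|)^{1/2}\,\|Y\|_{(2)}^{1/2}\,\Big\|\sum_q\nu_q\Big\|_{(4)}
  \lesssim Q^{27/32}\log^{1/4}(2Q)\,(\rho L)^{1/2}N^{3/2}.
\]

\emph{Proof of \eqref{eq:moment}.} Expand $|G|^{32}$ into $Q^{32}$ products $G_{q_1}\cdots G_{q_{32}}$, with half of the factors conjugated. Each product has period $\Lambda=\operatorname{lcm}(q_1,\ldots,q_{32})\le(2Q)^{32}$ and absolute value at most $(2Q)^{16}$. The incomplete periods at the end of $[L]$ therefore contribute $\lesssim Q^{80}/L\le Q^{16}$ to \eqref{eq:moment}. It remains to bound the mean of each product over a full period.

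Suppose that some maximal prime power dividing $\Lambda$ divides only one of the $q_i$. Then no sum $\sum_i\pm a_i/q_i$ of reduced fractions is an integer, and the mean is zero.

Otherwise, encode $z\bmod\Lambda$ by the base-$p$ digits of $z\bmod p^s$, for all maximal prime powers $p^s$ dividing $\Lambda$. The factor $G_{q_i}$ is a function of the digits that encode $z\bmod q_i$, and every digit belongs to at least two factors. For any two or more functions $h_i$ of one digit $y$, Cauchy--Schwarz gives $\sum_y\prod_i|h_i(y)|\le\prod_i(\sum_y|h_i(y)|^2)^{1/2}$. Applying this to one digit after another,
\[
  \sum_{z\bmod\Lambda}\prod_i|G_{q_i}(z)|\le\prod_i\Big(\sum_{z\bmod q_i}|G_{q_i}(z)|^2\Big)^{1/2}\le(2Q)^{16}.
\]
At most $\tau(\Lambda)^{32}$ tuples have least common multiple $\Lambda$. So the means total at most $(2Q)^{16}\sum_{\Lambda\le(2Q)^{32}}\tau(\Lambda)^{32}/\Lambda\lesssim Q^{17}$.
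\end{proof}

For large moduli, the periods above no longer fit into $[L]$. We use instead that a bounded matrix of small norm has a small sum over $T\times T$.

\begin{lemma}[Matrices of small norm]\label{lem:large}
Let $M$ be a fixed symmetric $L\times L$ matrix with entries in $[-1,1]$ and operator norm at most $L^{63/64}$. Then
\[
  \E\sum_{x,y\in T}M(x,y)\lesssim N^2L^{-1/1100}.
\]
\end{lemma}

\begin{proof}
Let $s=\lfloor L^{1/256}\rfloor$, so that $M$ has norm at most $L/s^4$. For a sequence $\mathbf z=(z_1,\ldots,z_i)$ in $[L]$ with $0\le i\le s$, define
\[
  g_{\mathbf z}(x)=\sum_{l\le i}M(x,z_l),\qquad
  E_{\mathbf z}=\Big\{y\in[L]:\sum_{x\in[L]}g_{\mathbf z}(x)^3M(x,y)>L\Big\}.
\]
Since $|g_{\mathbf z}|\le s$, we have $L^2|E_{\mathbf z}|\le(L/s^4)^2\cdot s^6L$, and so $|E_{\mathbf z}|\le L/s^2$.

Call $\mathbf z=(z_1,\ldots,z_s)$ a \defn{fingerprint} if $z_{i+1}\notin E_{(z_1,\ldots,z_i)}$ for all $i<s$. For a fingerprint, let $\Psi_i$ be the mean of $g_{(z_1,\ldots,z_i)}^4$ over $[L]$. For $|b|\le1$ we have $(a+b)^4\le a^4+4a^3b+8a^2+3$. Therefore
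\[
  \Psi_{i+1}\le\Psi_i+4+8\sqrt{\Psi_i}+3\le(\sqrt{\Psi_i}+4)^2,
\]
and so $\Psi_s\le16s^2$.

Let $Y_1$ be the maximum of $|T\cap E_{\mathbf z}|$ over all sequences of length at most $s$. Let $Y_2$ be the maximum of $\frac1s\sum_{x\in T}|g_{\mathbf z}(x)|$ over all fingerprints. Neither family depends on $T$. Lemma~\ref{lem:family} with $H\asymp s\log L$ and $p=4$ gives
\[
  \|Y_1\|_{(4)}\lesssim N\Big(\frac{\log L}s\Big)^{1/2},\qquad
  \|Y_2\|_{(4)}\lesssim N\Big(\frac{\log L}s\Big)^{1/4}.
\]

Now let $T'=\{y\in T:\sum_{x\in T}M(x,y)>Y_2\}$. If $|T'|>Y_1$, then no $E_{\mathbf z}$ contains $T'$, so we can choose a fingerprint $\mathbf z$ inside $T'$ one element at a time. It satisfies $\frac1s\sum_{x\in T}g_{\mathbf z}(x)>Y_2$, a contradiction. Hence $|T'|\le Y_1$, and
\[
  \sum_{x,y\in T}M(x,y)\le|T|(Y_1+Y_2).
\]
Take expectations and apply Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
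We may assume $\rho\le1$. Put $K=1+\rho k\le2k$. Let $\varphi=P$ in case (a) and $\varphi=\kappa$ in case (b). In both cases $\varphi$ is even and nonnegative. By (Q2), the quantity to be bounded is at most
\[
  \rho k+2\sum_{i<j<k}\varphi(r_j-r_i)\le\rho k+4\sum_{a=1}^k\sum_{b=1}^{2k}\varphi(ab).
\]
Group the values of $a$ into ranges $[R,2R)$, where $R\le k$ is a power of two. Fix $R$ and put $L=8Rk\le n$. Every product $ab$ in this group is at most $L/2$, so it equals $|z-z'|$ for at least $L$ ordered pairs $z,z'\in[L]$.

Let $c_q(d)=\sum_b^*e(bd/q)$ be the Ramanujan sum. It satisfies $\ind[a\mid d]=\frac1a\sum_{q\mid a}c_q(d)$ and $|c_q(d)|\le\gcd(q,d)$. The sum of $\varphi(ab)$ over the group is therefore at most
\begin{equation}\label{eq:group}
  \frac1L\sum_{z\ne z'}\varphi(z-z')\sum_{R\le a<2R}\ind[a\mid z-z']
  =\sum_{q<2R}\frac{w_q}L\sum_{z\ne z'}\varphi(z-z')\,c_q(z-z').
\end{equation}
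Here $w_q$ is the sum of $1/a$ over the multiples $a$ of $q$ in $[R,2R)$, so $0\le w_q\le2/q$.

\emph{Small moduli.} Let $Q\le L^{1/64}$ be a power of two, and consider $q\in[Q,2Q)$. Including the terms $z=z'$ can only increase the inner sum on the right of \eqref{eq:group}. In case (a), that sum then equals $\E\nu_q^2$. In case (b), it equals $\sum_b^*\Var(\sum_{z\in T}e(bz/q))\le\E\nu_q^2$. By Lemma~\ref{lem:small}, these moduli contribute $\lesssim Q^{-1/8}\Gamma_R$, where
\[
  \Gamma_R=(\rho\sqrt L)^{1/2}(1+\rho\sqrt L)^{3/2}\lesssim(R/k)^{1/4}K^2 .
\]
Summing over $Q$ and $R$ gives $\lesssim K^2$, as needed for (a).

In case (b), the inner sum is also at most $qL$, because $\kappa\ge0$ and $\sum_d\kappa(d)\le1$. So the contribution is
\[
  \lesssim\min\{Q,\ Q^{-1/8}\Gamma_R\}\le Q^{1/10}(Q^{-1/8}\Gamma_R)^{9/10}=Q^{-1/80}\,\Gamma_R^{9/10}.
\]
Summing over $Q$ and $R$ now gives $\lesssim K^{9/5}$.

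\emph{Large moduli.} The remaining moduli satisfy $L^{1/64}<q<2R\le\sqrt L$. Let $M_0(z,z')=\sum_qw_qc_q(z-z')$, summed over these $q$. The large sieve inequality \cite{Mont} states that, for all vectors $v\in\mathbb C^L$,
\[
  \sum_{q\le\sqrt L}\sum\nolimits_b^*\Big|\sum_{z\in[L]}v_ze(bz/q)\Big|^2\le2L\|v\|_2^2 .
\]
Hence $M_0$ has norm at most $4L^{63/64}$. Its diagonal entries lie in $[0,2\sqrt L]$, so replacing them by zero gives a matrix $M_1$ of norm at most $6L^{63/64}$. An entry of $M_1$ with $|z-z'|=d\geq1$ has absolute value at most
\[
  2\sum_{q\le L}\frac{\gcd(q,d)}q\le2\tau(d)(1+\log L)=L^{o(1)}.
\]
Lemma~\ref{lem:large} thus applies to $M_1$ after division by a factor $L^{o(1)}$. In case (a), the large moduli contribute
\[
  \frac1L\E\sum_{z,z'\in T}M_1(z,z')\lesssim\frac{N^2}L\,L^{-\eta}\lesssim K^2L^{-\eta}.
\]
Replacing $P$ by $\kappa$ changes this by at most $\frac{\rho^2}L|\sum_{z,z'\in[L]}M_1(z,z')|\le6\rho^2L^{63/64}\lesssim K^2L^{-\eta}$. In both cases, summing over $R$ gives $\lesssim K^2k^{-\eta}\lesssim K^{2-\eta}$.
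\end{proof}

\subsection{A Feedback Loop Without Random Offsets}

We now return to the Poissonized anti-Robin Hood table and set up the cut. Fix integers $j\ge C\ge2$, put $k=Cj$ and $\ell=r_j$, and assume that $3k\le k_*$. Let
\[
  I=[-2\ell,-\ell),\qquad Z=[r_k,r_{3k}),\qquad K=kf_{3k}.
\]
The interval $[-2\ell,r_{3k})$ is shorter than $n$, so we treat its elements as integers. Call $x\in I$ and $z$ \defn{neighbors} if $z=x+r_i$ for some $2k\le i<3k$. By (Q1), all $k$ neighbors of $x$ lie in $Z$. Define three random sets:
\begin{itemize}
\item $W=I\cap U_j$ is the group of waiting homes.
\item $\Phi$ is the set of $z\in Z$ that are still free after all rounds $i$ with $r_i\le z$.
\item $D$ is the set of $z\in\Phi$ that are filled, during the first $3k$ rounds, from a home in $[-2\ell,0)$.
\end{itemize}
Let $\deg(z)$ be the number of neighbors of $z$ in $W$.

By Lemma~\ref{lem:rounds}(b), $W$ depends only on the homes in $[-2\ell,0)$, and $\Phi$ depends only on the homes in $[0,r_{3k})$. So \emph{$W$ and $\Phi$ are independent}. Also $F_{3k}\cap Z\subseteq\Phi\subseteq F_k$. In particular, a key that fills a slot of $D$ was still waiting after $k$ rounds, and so
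\begin{equation}\label{eq:D}
  \E|D|\le2\ell u_k .
\end{equation}

\begin{lemma}\label{lem:cut}
In this setting,
\[
  u_{3k}\lesssim u_jK^{-\eta}+\frac1{K\ell}\,\E\sum_{z\in D}\deg(z).
\]
\end{lemma}

\begin{proof}
Call $x\in I$ \emph{poor} if it has fewer than $K/2$ neighbors in $\Phi$. The number of its neighbors in $F_{3k}$ has mean $K$. By Proposition~\ref{prop:core}(b) and Chebyshev's inequality, $x$ is poor with probability $\lesssim K^{-\eta}$. (This is trivial if $K<1$.) By independence, the expected number of poor homes in $W$ is $\lesssim\ell u_jK^{-\eta}$.

Suppose that $x\in I\cap U_{3k}$, and let $z=x+r_i\in\Phi$ be a neighbor of $x$. Since $x$ tried $z$ in round $i$, the slot was filled in some round $i'\le i$. Since $z\in\Phi$, we have $r_{i'}>z$. So $z$ was filled from the home $z-r_{i'}\in[x,0)$, and $z\in D$.

Thus each home in $I\cap U_{3k}\subseteq W$ that is not poor has at least $K/2$ neighbors in $D$. There are at most $\frac2K\sum_{z\in D}\deg(z)$ such homes. Finally, $\E|I\cap U_{3k}|\ge\ell u_{3k}/2$ by Lemma~\ref{lem:rounds}(c).
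\end{proof}

\begin{proposition}\label{prop:arhshort}
Let $\chi(i)=i^{-1}(1+\eps i)^{-1/2}$. Then $u_i\lesssim\chi(i)$ for all $0<\eps<1$ and $1\le i\le k_*$.
\end{proposition}

\begin{proof}
We first make Lemma~\ref{lem:cut} explicit. By (Q1), a slot has at most $\ell/k+1\le2k/C^2$ neighbors in $I$. So $\E\deg(z)\le2ku_j/C^2$. Proposition~\ref{prop:core}(b), applied to $U_j$, gives $\Var\deg(z)\lesssim(1+ku_j)^{2-\eta}$. By Cauchy--Schwarz, the inclusion $D\subseteq\Phi$, and independence,
\[
  \E\sum_{z\in D}\deg(z)\le\frac{2ku_j}{C^2}\,\E|D|+(\E|D|)^{1/2}\Big(\sum_{z\in Z}f_k\Var\deg(z)\Big)^{1/2}.
\]
Using \eqref{eq:D} and $|Z|\lesssim C^2\ell$, we obtain
\begin{equation}\label{eq:loop}
  u_{3k}\lesssim u_jK^{-\eta}+\frac{u_ju_k}{C^2f_{3k}}+\frac CK\sqrt{u_kf_k}\,(1+ku_j)^{1-\eta/2}.
\end{equation}
The hidden constant does not depend on $C$.

Let $B$ be the maximum of $u_i/\chi(i)$ over $1\le i\le k_*$, attained at $i_0$. Let $C$ be a large constant, chosen below. We may assume that $B\ge1$ and $i_0\ge3C^2$, since otherwise $u_{i_0}\le1$ bounds $B$ in terms of $C$. Take $j=\lfloor i_0/(3C)\rfloor$, so that $3k\le i_0\le6k$, and put $v=B\chi(k)$. Since $u_i$ is nonincreasing, the choice of $B$ gives
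\[
  u_{3k}\asymp u_k\asymp v,\qquad f_{3k}\asymp f_k\asymp\eps+v,\qquad u_j\le C^{3/2}v .
\]
Let $V=k\sqrt{v(\eps+v)}$. Then $kv\le V\lesssim K$, and
\[
  V^2=\frac{B\eps k}{\sqrt{1+\eps k}}+\frac{B^2}{1+\eps k}\ge B .
\]
Dividing \eqref{eq:loop} by $v$ gives
\[
  1\lesssim C^{3/2}V^{-\eta}+C^{-1/2}+\frac CV(1+C^{3/2}V)^{1-\eta/2}\lesssim C^{-1/2}+C^{5/2}B^{-\eta/4}.
\]
For a sufficiently large absolute constant $C$, this forces $B\lesssim1$.
\end{proof}

The same cut shows that keys almost never wrap around the table.

\begin{lemma}[Long displacements]\label{lem:arhlong}
If $\eps\ge n^{-1/2+\gamma}$, then $u_{k_*}\le n^{-\Omega(\log n)}$.
\end{lemma}

\begin{proof}
Take $C=2$ and $n^{1/2-\gamma/2}\le j\le k_*/6$. Then $K\ge\eps k\ge n^{\gamma/2}$. By Proposition~\ref{prop:arhshort}, $kf_k\lesssim K$ and $\ell u_j\lesssim k$.

Two distinct homes have at most $n^{o(1)}$ common neighbors, so $\sum_z\deg(z)^2\le|W|(k+n^{o(1)}|W|)$. This sum is also at most $n^3$. By \eqref{eq:tail}, $|W|\lesssim k\log n$ except with probability $\zeta=e^{-(\log n)^2/12}$. Writing $\bar u=u_j+n^3\zeta$ and using independence,
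\[
  \E\sum_{z\in\Phi}\deg(z)^2\le f_k\big(n^{o(1)}k\ell u_j+n^3\zeta\big)\le n^{o(1)}K\ell\bar u .
\]
Cauchy--Schwarz and \eqref{eq:D} give $\E\sum_{z\in D}\deg(z)\le n^{o(1)}\sqrt K\,\ell\bar u$. Lemma~\ref{lem:cut} then yields
\[
  u_{6j}\le n^{-\eta\gamma/3}(u_j+n^3\zeta).
\]
Starting from $j=\lceil n^{1/2-\gamma/2}\rceil$, we can apply this inequality $\Omega(\log n)$ times.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arh}}

By Lemma~\ref{lem:rounds}(a), adding keys cannot decrease the number of keys waiting after $k$ rounds. With exactly $m\ge n/2$ keys, its expectation is therefore at most $2nu_k$. By symmetry, a fixed stored key needs more than $k$ probes with probability at most $4u_k$. By Proposition~\ref{prop:arhshort} and Lemma~\ref{lem:arhlong}, its expected query time is
\[
  \lesssim1+\sum_{k\ge1}\frac1{k\sqrt{1+\eps k}}+nu_{k_*}=O(\log\eps^{-1}).
\]
A query for an absent key stops no later than the probe at which that key would end up if it were inserted. The bound for this case follows by applying the above to $m+1$ keys, with $\gamma/2$ in place of $\gamma$. \qed

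\section{Upper Bounds for the Default Ordering}
\label{sec:default}

In this section we prove the upper bounds in the following two theorems.

\begin{theorem}\label{thm:default}
Fix $\gamma>0$ and let $n^{-1/2+\gamma}\le\eps\le1$. In a quadratic probing table with $n$ slots, load factor $1-\eps$, and the default ordering, an insertion or an unsuccessful query takes expected time $\Theta(\eps^{-1})$.
\end{theorem}

\begin{theorem}\label{thm:prime}
If $n$ is prime, then the same expected time is $O(\eps^{-1}\log^4\eps^{-1})$ for all $1/n\le\eps\le1/2$.
\end{theorem}

For a set $S$, let $X_k(S)$ be the number of $j<k$ with $r_j\bmod n\in S$. In the Poissonized table of intensity $1-\eps$, let $f\ge\eps$ be the density of $F$. For $k\le n$, a new key needs more than $k$ probes with probability
\[
  p(\eps,k)=\Pr[X_k(F)=0].
\]
Proposition~\ref{prop:core}(b) and Chebyshev's inequality give
\begin{equation}\label{eq:weak}
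  p(\eps,k)\lesssim(\eps k)^{-\eta}\qquad(1\le k\le k_*).
\end{equation}
This tail is not summable. We strengthen it by comparing the table with one made of independent blocks. The error in the comparison is controlled by
\[
  B=\sup\big\{(\eps k)^{3/2}p(\eps,k):0<\eps\le1,\ 1\le k\le k_*\big\},
\]
which is finite for each $n$. The comparison will in turn show that $B\lesssim1$.

\subsection{Reduction to Independent Blocks}

Let $\ell\ge1$ be an integer with $2\ell\le k_*^2$. Starting from a uniformly random slot, called the \defn{shift}, lay down $\lfloor n/(2\ell)\rfloor$ consecutive \defn{blocks} of length $2\ell$. Build a local table in each block from the keys with homes in it, discarding any key whose next probe would leave the block. Let $\Floc$ be the set of slots that lie in the right half of a block and are free in its local table.

Given the shift, the local tables are independent. By Lemma~\ref{lem:mono}, every slot of $F$ in a block is free in the local table. Let $D=\Floc\setminus F$.

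\begin{lemma}\label{lem:blocks}
The set $D$ is $\rho$-tame for $\rho=10B\eps^{-1/2}\ell^{-3/4}$.
\end{lemma}

\begin{proof}
Let the keys arrive at each home at rate $1$ during the time interval $[0,t]$, where $t=1-\eps$. Consider a key that arrives at time $s$ at the $b$-th slot from the right end of a block. By (Q1), its first $\lceil\sqrt b\rceil$ probes lie in the block. If it is discarded, then these slots are occupied locally, and hence also in the true table. So the expected number of keys discarded from the block is at most
\[
  \int_0^t\sum_{b=1}^{2\ell}p(1-s,\lceil\sqrt b\rceil)\,ds
  \le B\int_0^t(1-s)^{-3/2}ds\sum_{b=1}^{2\ell}b^{-3/4}\le\rho\ell .
\]

Let $\pi_a(s)\ge1-s$ be the probability that the $a$-th slot from the left is locally free at time $s\le t$. The sum $\sum_{a=1}^{2\ell}(\pi_a(s)-(1-s))$ is the expected number of keys discarded by time $s$. Moreover, $\pi_a(s)\le\pi_{a-1}(s)$. Indeed, slot $a$ is unaffected by anything to its right, so deleting the keys of the first home turns $\pi_a$ into $\pi_{a-1}$, and deleting keys can only free slots. Hence $\pi_a(s)\le1-s+\rho$ for all $a>\ell$.

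Fix the shift, and let $A$ be a set of slots in right halves. For $\lambda\ge0$, apply Lemma~\ref{lem:shift} with parameter $-2\lambda$ to the number of locally occupied slots in $A$. Since $1-\lambda\le\phi(-2\lambda)\le1$, we get
\[
  \log\E e^{2\lambda|\Floc\cap A|}\le2\lambda\big(1-t\phi(-2\lambda)+\rho\big)|A|\le2\lambda(\eps+\lambda+\rho)|A| .
\]
Since $F$ is regular, $\log\E e^{-2\lambda|F\cap A|}\le(-2\lambda\eps+4\lambda^2)|A|$. As $|D\cap A|=|\Floc\cap A|-|F\cap A|$, Cauchy--Schwarz gives $\log\E e^{\lambda|D\cap A|}\le(\rho\lambda+3\lambda^2)|A|$. The bound extends to all $A$, because $D$ lies in the right halves. Averaging over the shift preserves the bound and makes the distribution of $D$ rotation invariant.
\end{proof}

\subsection{Upper Bounds for Short Displacements}

\begin{proposition}\label{prop:short}
For all $0<\eps\le1$ and $1\le k\le k_*$, we have $p(\eps,k)\lesssim(\eps k)^{-3/2}$.
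\end{proposition}

\begin{proof}
Choose $\eps$ and $k$ such that $K=\eps k$ satisfies $K^{3/2}p(\eps,k)\ge B/2$. By \eqref{eq:weak},
\begin{equation}\label{eq:BK}
  B\lesssim K^{3/2-\eta}.
\end{equation}
We may therefore assume that $K$ exceeds a large absolute constant. Let $\theta=\eta/3$, and use blocks with $\ell=\lceil k^2K^{-\theta}\rceil$.

Fix the shift. By (Q1), the interval $[0,r_{k-1}]$ contains $\gtrsim K^\theta$ whole blocks, and the right half of each contains $\gtrsim kK^{-\theta}$ of the offsets $r_0,\ldots,r_{k-1}$. For one such block, count how many of these offsets lie in $F$. The count has mean $\gtrsim fkK^{-\theta}\ge K^{1-\theta}$. By Proposition~\ref{prop:core}(b), its variance is $\lesssim(fk)^{2-\eta}$, which is $\lesssim K^{-\eta/3}$ times the squared mean. So with probability at least $1/2$, the count is at least half its mean.

The corresponding counts for $\Floc$ are at least as large, and they are independent. By a Chernoff bound, there is an absolute constant $c>0$ such that $X_k(\Floc)\ge cK$, except with probability $e^{-cK^\theta}$.

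If $X_k(F)=0$, then $X_k(D)=X_k(\Floc)$. Now average over the shift. Lemma~\ref{lem:blocks} applies with $\rho k\lesssim BK^{-1/2+\eta/4}$, so Proposition~\ref{prop:core}(a) gives
\[
  p(\eps,k)\le e^{-cK^\theta}+\frac{\E X_k(D)^2}{(cK)^2}\lesssim K^{-2}+B^2K^{-3+\eta/2}.
\]
Multiplying by $K^{3/2}$ and using \eqref{eq:BK}, we obtain $B\lesssim1+BK^{-\eta/2}$. Since $K$ is large and $B$ is finite, $B\lesssim1$.
\end{proof}

\subsection{Upper Bounds for Long Displacements}

For $k>k_*$, the probes may wrap around the table. Here we can afford to lose factors of $n^{o(1)}$, and the following decomposition suffices. It is proved in Appendix~\ref{app:fourier} by standard Weyl differencing.

\begin{lemma}\label{lem:fourier}
Let $n\geq2$ and $1\le k\le n$. There are real functions $\psi_1,\psi_2$ on $\Z_n$ such that $X_k(S)=\sum_{z\in S}(\psi_1(z)+\psi_2(z))$ for all $S$, and such that, with $g(d)=\sum_z\psi_2(z)\psi_2(z+d)$,
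\[
  \|\psi_1\|_2\le kn^{-1/2+o(1)},\qquad\|g\|_2\lesssim k\log^{3/2}n,\qquad\sum_dg(d)=0 .
\]
If $n$ is prime and $k<n/4$, then $\psi_1$ is the constant $k/n$.
\end{lemma}

\begin{proposition}\label{prop:long}
If $\eps\ge n^{-1/2+\gamma}$ and $k_*\le k\le n$, then $p(\eps,k)\le n^{-\gamma+o(1)}/(\eps k)$.
\end{proposition}

\begin{proof}
Use blocks with $\ell=\lceil n^{1-\gamma/2}\rceil$. Since $B\lesssim1$, Lemma~\ref{lem:blocks} applies with $\rho\lesssim n^{-1/2-\gamma/8}$. In particular, $D$ is $n^{-1/2}$-tame.

\emph{Step 1: $X_k(\Floc)$ is large.} Call the shift \emph{good} if at least $k/6$ of the first $k$ probes land in right halves. The right halves cover at least a third of the table, so the shift is good with probability at least $1/6$.

Fix a good shift. Let $Y_b$ be the contribution of the right half of block $b$ to $X_k(F)$. Then $\mu=\sum_b\E Y_b\ge fk/6$. Each residue modulo $n$ equals $r_i-r_j$ for at most $n^{o(1)}k^2/n$ pairs of distinct indices $i,j<k$. Since $F$ is regular,
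\[
  V:=\sum_b\E Y_b^2\le fk+n^{o(1)}\frac{k^2}n\sum_{|d|<\ell}P(d)
  \le fk+n^{o(1)}\frac{k^2}n(2\ell f^2+1)\le n^{-\gamma/3}(fk)^2 .
\]
The contributions of the blocks to $X_k(\Floc)$ are independent, and each is at least the corresponding $Y_b$. So for $\lambda\ge0$,
\[
  \E e^{-\lambda X_k(\Floc)}\le\prod_b\E e^{-\lambda Y_b}\le e^{-\lambda\mu+\lambda^2V/2}.
\]
Taking $\lambda=\mu/(2V)$ shows that $X_k(\Floc)\ge\eps k/12$, except with probability $e^{-\mu^2/(8V)}=n^{-\omega(1)}$. The event $X_k(F)=0$ is independent of the shift, and on this event $X_k(D)=X_k(\Floc)$. Therefore
\begin{equation}\label{eq:viaD}
  p(\eps,k)\le6\Pr[X_k(D)\ge\eps k/12]+n^{-\omega(1)}.
\end{equation}

\emph{Step 2: $X_k(D)$ is small.} For any fixed function $h$ on $\Z_n$, we claim that with probability $1-n^{-\omega(1)}$,
\begin{equation}\label{eq:l2}
  \sum_{z\in D}|h(z)|\lesssim\|h\|_2\log^2n .
\end{equation}
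To see this, rank the slots by decreasing $|h|$, and let $A_i$ contain those with ranks in $[2^i,2^{i+1})$. On $A_i$ we have $|h|\le2^{-i/2}\|h\|_2$. By \eqref{eq:tail}, with the stated probability we have $|D\cap A_i|\le2^{i/2}(1+\log n)$ for all $i$. Summing over $i$ proves the claim.

With $h=\psi_1$, the claim shows that $\sum_{z\in D}\psi_1(z)\le\eps k/24$ with probability $1-n^{-\omega(1)}$. With $h=g$, it gives
\[
  \E\Big(\sum_{z\in D}\psi_2(z)\Big)^2=\sum_dg(d)\Pr[0,d\in D]
  \le\E\Big[\ind[0\in D]\sum_{d\in D}|g(d)|\Big]\le kn^{-1/2+o(1)} .
\]
By Markov's inequality, the right side of \eqref{eq:viaD} is at most $kn^{-1/2+o(1)}/(\eps k)^2\le n^{-\gamma+o(1)}/(\eps k)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:default} and~\ref{thm:prime}}

Let $J\le2n$ be the number of probes that a new key makes in the table with exactly $m$ keys. This is also the cost of an unsuccessful query. We have $\E J\le2\sum_{k<n}\Pr[J>k]$.

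\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:default}]
By Poissonization, $\Pr[J>k]\le2p(\eps,k)$. Propositions~\ref{prop:short} and~\ref{prop:long} give
\[
  \E J\lesssim1+\sum_{k\ge1}\min\{1,(\eps k)^{-3/2}\}+\sum_{k=k_*}^n\frac{n^{-\gamma+o(1)}}{\eps k}=O(\eps^{-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
By Theorem~\ref{thm:default}, we may assume that $n$ is large and $\eps\le n^{-1/3}$. Fix $1\le k<n/4$, and take $\psi_2$ and $g$ from Lemma~\ref{lem:fourier}. In the Poissonized table, let $Y_z=\sum_{z'\in F}g(z'-z)$. This has mean zero.

By regularity, $\||F\cap A|-f|A|\|_{(p)}\lesssim\sqrt{p|A|}$ for every $A$ and $p\ge1$. We apply this to the translates by $z$ of the level sets $\{g>v\}$ and $\{g<-v\}$, and integrate over $v$:
\[
  \|Y_z\|_{(p)}\lesssim\sqrt p\int_0^{\|g\|_2}\min\{\sqrt n,\ \|g\|_2/v\}\,dv\lesssim\sqrt p\,k\log^{5/2}n .
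\]
Taking $p=4\log n$ shows that $\max_z|Y_z|\lesssim k\log^3n$, except with probability $n^{-3}$. The Poissonized table has exactly $m$ keys with probability $\gtrsim n^{-1/2}$. So the same bound holds in the table with $m$ keys, except with probability $n^{-2}$.

Suppose that it holds. Then
\[
  \sum_{x\in\Z_n}\Big(X_k(F-x)-\frac{k|F|}n\Big)^2=\sum_{z\in F}Y_z\lesssim|F|\,k\log^3n .
\]
Since $|F|=\eps n$, the fraction of homes $x$ with $X_k(F-x)=0$ is $\lesssim\log^3n/(\eps k)$. Hence $\Pr[J>k]\lesssim\log^3n/(\eps k)$ for $k<n/4$, and by monotonicity for all $k\le n$. Summing over $k$ and using $\log n\le3\log\eps^{-1}$ completes the proof.
\end{proof}

\section{Lower Bounds for Both Orderings}
\label{sec:lower}

Under the default ordering with exactly $m$ keys, each slot is free with probability $\eps$, by symmetry. So $\Pr[J\le k]\le\eps k$, and $\E J=\Omega(\eps^{-1})$. This completes the proof of Theorem~\ref{thm:default}. A successful query retraces the insertion of its key. For $n^{-1/2+\gamma}\le\eps\le1/2$, its expected cost, averaged over the stored keys, is therefore
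\[
  \frac1m\sum_{i<m}\Theta\Big(\frac n{n-i}\Big)=\Theta(\log\eps^{-1}).
\]

For anti-Robin Hood ordering, Hu et al.\ \cite[Section 5.3]{HKLa} prove that, for every increasing offset sequence and $4n^{-1/2}\log n\le\eps\le1/2$, a stored key needs $\Omega(\log\eps^{-1})$ expected probes. Their proof uses only the first $O(\eps^{-1})$ rounds, so it is unaffected by our final scan. Hence Theorem~\ref{thm:arh} is tight.

\appendix

\section{Proofs of Facts from Section~\ref{sec:prelim}}
\label{app:facts}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
Treat a deleted key as a key with an empty list. Suppose that two runs have occupied sets $O\subseteq O'$, and that the next key's list in the first run is a prefix of its list in the second. If the key takes slot $z$ in the first run, then all its earlier probes lie in $O'$. So either $z\in O'$, or the key also takes $z$ in the second run. The inclusion is thus preserved. If the two lists are equal and the key is placed in the second run, then it is also placed in the first. So such a key cannot increase $|O'|-|O|$.
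\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rounds}]
Round $j$ pairs each home $x$ with the slot $x+r_j$, and this pairing is a bijection. A pair with $a$ waiting keys and $b\in\{0,1\}$ vacancies ends the round with $(a-b)_+$ waiting keys and $(b-a)_+$ vacancies.

(a) Suppose that two runs differ in one of the two stated ways before a round, as they do initially. Then $a-b$ is larger by one in exactly one pair. After the round, the runs again differ in one of the two ways.

(b) By induction, before round $j$ the states of both $x$ and $x+r_j$ depend only on the homes in $[x,x+r_j]$. The same then holds after the round.

(c) Give home $0$ an unlimited supply of keys, and let $G$ be the number that it places in $k$ rounds. Then $G$ is independent of the true number $Y$ of keys at home $0$. The true run agrees with this one until home $0$ is exhausted, so $(Y-G)_+$ keys are waiting there after $k$ rounds. Since $Y$ is Poisson with mean at most $1$, we have $\Pr[Y\ge i+1]\le\frac12\Pr[Y\ge i]$ for $i\ge1$. Hence $\Pr[Y>G]\le\E(Y-G)_+\le2\Pr[Y>G]$.
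\end{proof}

\section{Fourier Decomposition of the Offset Sequence}
\label{app:fourier}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
Let $W(\theta)=\sum_{j<k}e(r_j\theta)$, and let $\|\cdot\|$ denote the distance to the nearest integer. The difference $r_{j+h}-r_j$ is linear in $j$, with slope $2h$ for the squares and $h$ for the triangular numbers. Expanding $|W|^2$ and summing geometric series gives
\[
  |W(\theta)|^2\le\sum_{|h|<2k}\min\{k,\|h\theta\|^{-1}\}.
\]
Suppose that $\theta=a/q+\beta$, where $a/q$ is reduced, $q\le4k$, and $|\beta|\le1/(4kq)$. If $q\nmid h$, then $\|h\theta\|\ge\frac12\|ha/q\|$, so these terms total $\lesssim(k/q+1)\,q\log(2q)\lesssim k\log n$. If $q\mid h$, then $\|h\theta\|=|h\beta|$, so these terms total $\lesssim k+q^{-1}\min\{k^2,|\beta|^{-1}\log n\}$. Hence
\begin{equation}\label{eq:weyl}
  |W(\theta)|^2\lesssim\frac{\log n}q\min\{k^2,|\beta|^{-1}\}.
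\end{equation}

The function $\psi(z)=X_k(\{z\})$ has Fourier coefficients $W(b/n)$ for $b\in\Z_n$. Let $\psi_1$ be its projection onto the frequencies $b/n$ whose reduced denominator is at most $4k$, and let $\psi_2=\psi-\psi_1$. Both functions are real. The zero frequency belongs to $\psi_1$, so $\sum_dg(d)=0$. If $n$ is prime and $4k<n$, then it is the only frequency of $\psi_1$. In general, each divisor $q$ of $n$ is the denominator of at most $q$ frequencies. So \eqref{eq:weyl} with $\beta=0$ gives $\|\psi_1\|_2^2\lesssim\tau(n)k^2\log(n)/n$.

For a frequency $b/n$ of $\psi_2$, Dirichlet's approximation theorem provides a fraction $a/q$ as above, and $l=bq-an$ is nonzero. By \eqref{eq:weyl}, $|W(b/n)|^2\lesssim\min\{k^2/q,\ n/|l|\}\log n$. A pair $(q,l)$ arises only if $\gcd(q,n)$ divides $l$, and then from at most $\gcd(q,n)$ values of $b$. By Parseval's identity, $\|g\|_2^2$ is $\frac1n\sum|W(b/n)|^4$, summed over the frequencies of $\psi_2$. Comparing the sum over $l$ with an integral,
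\[
  \|g\|_2^2\lesssim\frac{\log^2n}n\sum_{q\le4k}\int_0^\infty\min\{k^2/q,\ n/y\}^2\,dy
  =\log^2n\sum_{q\le4k}\frac{2k^2}q\lesssim k^2\log^3n .\qedhere
\]
\end{proof}

\end{document}
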